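# The Birch and Swinnerton-Dyer formula at split primes for CM elliptic curves of analytic rank one over totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve with complex multiplication and analytic rank one over an arbitrary totally real field. We prove the $p$-part of the Birch and Swinnerton-Dyer formula for $E$ at every prime $p$ that splits in the CM field, including $p=2$ and the primes of bad reduction.

## 1. Introduction

Consider an elliptic curve $E$ over a totally real field $F$ whose $L$-function vanishes to order $r$ at $s=1$. According to the conjecture of Birch and Swinnerton-Dyer (BSD), $E(F)$ has rank $r$, the group $\mathrm{Sha}(E/F)$ is finite, and
$$\frac{L^{(r)}(E,1)}{r!\,\Omega_E\,\mathrm{Reg}(E/F)}=\frac{\#\mathrm{Sha}(E/F)\prod_v\mathrm{Tam}_v(E/F)}{(\#E(F)_{\rm tor})^2}.\tag{1.1}$$
The regulator uses the Néron–Tate pairing relative to $F$. In terms of an invariant differential $\omega$ and local Néron differentials $\omega_v$, the period is
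$$\Omega_E=|D_F|^{-1/2}\prod_{v\mid\infty}\int_{E(F_v)}|\omega|\prod_{v\nmid\infty}|\omega/\omega_v|_v.$$

**Theorem 1.1.** *Let $F$ be any totally real field. Let $E/F$ have complex multiplication by an order in the imaginary quadratic field $K$, and suppose that $\operatorname{ord}_{s=1}L(E,s)=1$. Then $E(F)$ has rank one and the left side of (1.1) is rational. For every prime $p$ split in $K$, the group $\mathrm{Sha}(E/F)[p^\infty]$ is finite and*
$$v_p\left(\frac{L'(E,1)}{\Omega_E\,\mathrm{Reg}(E/F)}\right)=v_p\left(\frac{\#\mathrm{Sha}(E/F)[p^\infty]\prod_v\mathrm{Tam}_v(E/F)}{(\#E(F)_{\rm tor})^2}\right).$$

Nothing is assumed about the reduction of $E$, the ramification of $p$ in $F$, or $p$-adic heights. The curve need not be a quotient of a Shimura curve.

For $F=\mathbb Q$, Wan, Xiang and Xu [WXX] prove (1.1) for CM curves of analytic rank one, after work at split primes in [PR, Ru, LLT]. The preprint [OA] treats all curves over $\mathbb Q$ of Selmer corank at most one. Over larger fields, Burungale–Flach [BF] (rank zero) and Castella [Ca] (rank one, split $p>3$) require the torsion points to generate an abelian extension of $K$, so that elliptic units are available. For general totally real $F$, Disegni [Di1, Di2] obtains one divisibility at ordinary primes. His route passes through the cyclotomic $p$-adic height and Hsieh's theorem [Hs].

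Theorem 1.1 thus extends the split part of the main theorem of [WXX] from $\mathbb Q$ to every totally real field. It falls short of the full formula: **we prove nothing about the valuation of (1.1) at primes inert or ramified in $K$**. For $F=\mathbb Q$ those primes are covered by [WXX].

### 1.1. A main conjecture over extensions of $K$

Let $\mathfrak p\mid p$ be a prime of $K$, let $K_\infty/K$ be the $\mathbb Z_p$-extension unramified outside $\mathfrak p$, and put $\Gamma=\mathrm{Gal}(K_\infty/K)$ and $W=W(\bar{\mathbb F}_p)$. Part 1 proves the following.

**Theorem 1.2.** *Let $L$ be a finite extension of $K$ and $M/L$ a finite abelian extension with group $G$. Let $S$ be a nonempty finite set of primes of $L$, none above $\mathfrak p$, such that $M/L$ is unramified outside $S$ and $\mathfrak p$. Then the $p$-adic $L$-function $\Theta_S$ of §3 and the Selmer determinant $f_S$ of §4 generate the same ideal of $\Lambda=W[G][[\Gamma]]$.*

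We attach to each finite-order character two polynomials, an analytic derivative and a regulator. A class number formula in the style of Colmez [Co] and Gross [Gr] shows that their products over all characters of $G$ agree. The regulators can be made irreducible, so unique factorization matches the two families up to a permutation. Artin induction and the known case $L=K$ show that the permutation is trivial.

We use the Eisenstein class of Kings–Sprang [KS] and the cocycles of Dasgupta–Spieß [DS]. The choice of auxiliary primes is modelled on [MR], and the limits over sequences of primes on [Sw].

### 1.2. A tame Gross–Zagier formula

In Part 2 we differentiate in the direction of a character ramified at one auxiliary prime $\ell\nmid p$. The derivative is a Mazur–Tate height [MT] (Theorem 7.1), which the choice of $\ell$ makes nonzero. The proof adapts the method of [PR, Di2] to the kernels of Yuan–Zhang–Zhang [YZZ]. Over $\mathbb Q$, moving tame characters and a tame height formula appear in [OA]. We use a decomposable Rankin–Selberg pair, as in [Ca, WXX].

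## 2. CM representations and local factors

### 2.1. Conventions

Fix a split prime $p$ and an isomorphism $\iota:\mathbb C\simeq\mathbb C_p$ inducing $\mathfrak p$. Write $a\doteq b$ if $a/b$ is a $p$-adic unit. Reciprocity maps send uniformizers to geometric Frobenius elements. If a character $\xi$ is unramified at $w$, then $\xi(w)$ is its value on a uniformizer.

Choose $E_0/W$ with CM by $\mathcal O_K$ and an isomorphism $\hat E_0\simeq\hat{\mathbb G}_m$ such that $\omega_0=dt/t$ has period lattice $\Omega\mathcal O_K$. The resulting map $\mathbb Q_p/\mathbb Z_p\simeq E_0[\mathfrak p^\infty]\simeq\mu_{p^\infty}$ is an additive character $\mathbf e$.

Let $[L:K]=g$. Put $L_{\mathfrak p}=L\otimes_KK_{\mathfrak p}$, with ring of integers $\mathcal O_{\mathfrak p}$ and norm $\mathrm N$ to $\mathbb Q_p$. Let $Y\subset L_{\mathfrak p}$ be the inverse different and $Y^\times$ its set of generators.

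A $p$-adic character $\xi$ of $G_L$ has *weight* $k$ if $\xi^\circ(x)=\xi(x)\mathrm N(x_{\mathfrak p})^{-k}$ is a smooth character of the finite idèles. For $k\ge1$ set
$$\gamma(\xi)=\int_{L_{\mathfrak p}^\times}\hat\phi(x)\xi^\circ(x)\,d^\times x,\qquad \phi=\xi^\circ|\cdot|^{-1}1_{Y^\times}.$$
Here $\mathcal O_{\mathfrak p}^\times$ has volume one, and the Fourier transform uses $\mathbf e(-\mathrm{Tr}\,xy)$ and the self-dual measure. By Tate's local functional equation, $\gamma(\xi)$ is a product of local $\gamma$-factors.

### 2.2. The Néron period

Let $E/F$ be as in Theorem 1.1 and take $L=FK$. By isogeny invariance [Mi, I.7], we may assume that $E$ has CM by $\mathcal O_K$. The character $\xi_E$ of $T=T_{\mathfrak p}E$ has weight one. Moreover $T_pE=\mathrm{Ind}_L^FT$ and $L(\xi_E^\circ,s)=L(E,s+1)$.

Let $S_0$ be a finite set of places of $F$ containing the bad places and those above $p\infty$. Let $S$ be the set of primes of $L$ above $S_0$ that do not divide $\mathfrak p$. Put
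$$e_S=\Omega^{-g}\gamma(\xi_E)\prod_{w\in S\text{ or }w\mid\mathfrak p}L_w(\xi_E^\circ,0)^{-1},\qquad t_S=\prod_{w\in S}\#E(L_w)[\mathfrak p^\infty]\prod_{w\mid\mathfrak p}\#E(L_w)[\bar{\mathfrak p}^\infty].$$

**Lemma 2.1.** *We have $e_S\doteq t_S\big/\big(\Omega_E\prod_v\mathrm{Tam}_v(E/F)\big)$.*

*Proof.* A place $v\nmid p$ of $F$ contributes $\#E(F_v)[p^\infty]\doteq\mathrm{Tam}_v\,L_v(E,1)^{-1}$ to $t_S$, as required.

Let $v\mid p$ have residue field of order $q=p^f$ and discriminant $D_v$. If $v$ is good, with unit root $\alpha$, it contributes $(1-\alpha)^2$ to $t_S$ and $\sqrt{D_v}(1-\alpha)^2$ to $\Omega^ge_S$, up to units. If $v$ is bad, the reduction is additive. Then $v$ contributes to $t_S$ the square of the order of the $\bar{\mathfrak p}$-part of the component group. By the self-duality of that group, this is $\doteq\mathrm{Tam}_v$. It contributes $\sqrt{D_v}\,\tau_v$ to $\Omega^ge_S$, where $\tau_v$ is the Gauss sum of $\xi_E^\circ$ on $\mathcal O_v^\times$.

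Take $\omega$ minimal above $p$. For each embedding $\sigma$ of $F$, an $\mathcal O_K$-linear isogeny $E_0\to E^\sigma$ of degree prime to $p$ pulls $\omega^\sigma$ back to $\lambda_\sigma\omega_0$. Complex conjugation exchanges the $\mathfrak p$-part and the $\bar{\mathfrak p}$-part of the period lattice. So the real period generates the $\mathfrak p$-part, and $E^\sigma(\mathbb R)$ is connected if $p=2$. Hence $\Omega_E\doteq\Omega^g|D_F|^{-1/2}\prod_\sigma\lambda_\sigma$. It remains to show that $\tau_v\prod_{\sigma\mid v}\lambda_\sigma\doteq1$ at each bad $v\mid p$.

Suppose that $p$ is odd. Inertia acts on $\lambda_\sigma$ through $\xi_E^\circ$, which there has order $n\mid p-1$. By minimality, $v(\lambda_\sigma)=-a/n$ with $0<a<n$. Thus $\xi_E^\circ(u)=\mathrm{Teich}(u)^{-a(q-1)/n}$. Stickelberger's theorem gives $v_p(\tau_v)=fa/n=-\sum_{\sigma\mid v}v_p(\lambda_\sigma)$.

Suppose that $p=2$. Then $E/F_v$ is the twist of a curve $y^2+xy=x^3+b$, with $b$ a unit, by a quadratic extension of some conductor exponent $a$. We have $v_p(\tau_v)=fa/2$. Let $s$ generate the integers of that extension and put $u=s-\bar s$. The equation $(y-sx)(y-\bar sx)=x^3+u^6b$ is an integral model of $E$ with scaling factor $u$, and $v(u)=a/2$.

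For any integral model, the change of variables to the good model satisfies $u=a_1+2s'$ with $s'$ integral, and $\bar u=-u$. Hence $u=s'-\bar s'$ and $v(u)\ge a/2$. Therefore $v(\lambda_\sigma)=-a/2$. ∎

# Part 1. The main conjecture

In this part $L/K$ is any extension of degree $g$. Unless stated otherwise, $\xi:G_L\to\Lambda^\times$ is the tautological character. We shall use the following observation.

(∗) *Modulo a prime of $\Lambda$ of height at most one, $\xi$ is not the cyclotomic character on any decomposition group above $\mathfrak p$.*

In characteristic $p$ this holds because $\xi$ has infinite order on inertia. In characteristic zero, let $\alpha$ generate a power of $\mathfrak p$. Then $\xi$ kills a power of $\alpha\in K_{\mathfrak p}^\times$, while the cyclotomic character sends $\alpha$ to $\bar\alpha^{-1}$.

## 3. Analytic side: the Eisenstein class

### 3.1. Construction

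Fix a prime $\mathfrak c\nmid p$ of $L$ outside $S$. Let $\mathbb A$ be the finite adèles away from $\mathfrak{pc}$, and let $\mathcal U\subset L^\times$ consist of the elements that are units at $\mathfrak{pc}$.

For a fractional ideal $\mathfrak a$ prime to $\mathfrak{pc}$, put $A_{\mathfrak a}=\mathfrak a\otimes_{\mathcal O_K}E_0$. Inclusions of ideals give étale isogenies. These identify all the formal groups with $\hat A=\mathcal O_{\mathfrak p}\otimes\hat{\mathbb G}_m$, whose character group is $Y$. The module $\mathcal W=W[[Y]]\,d\log t$ of $g$-forms on $\hat A$ is thus the module of measures on $Y$.

We use two results of [KS, §§2–3], with $A=A_{\mathfrak a}$.

**(KS1)** The completed Poincaré bundle $\hat{\mathcal P}$ is functorial for isogenies. It has an augmentation to $\mathcal O_A$ and a canonical section over $A[\mathfrak c]$. The group $H^i(A,\hat{\mathcal P}\otimes\Omega_A^g)$ is $W$ for $i=g$ and zero otherwise. Consequently $H^i(A\smallsetminus A[\mathfrak c],\hat{\mathcal P}\otimes\Omega_A^g)$ vanishes for $i<g-1$, and for $i=g-1$ it contains a unique class with residue $N\mathfrak c\,[0]-A[\mathfrak c]$.

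**(KS2)** Let $z_\sigma$, for $\sigma\in\mathrm{Hom}_K(L,\mathbb C)$, be the coordinates on $A(\mathbb C)$ given by $\omega_0$. Let $x\in L/\mathfrak a$ lie outside $A[\mathfrak c]$, and let $U\subset\mathcal O_L^\times$ be a sufficiently small subgroup of finite index. Apply the augmentation and $\prod_\sigma(\partial/\partial z_\sigma)^{k-1}$ to the $U$-equivariant class of (KS1), evaluate at $x$, and cap with the fundamental class of $U$. Up to a fixed orientation sign, the result is
$$\left(\frac{(-1)^{k-1}(k-1)!}{\Omega^k}\right)^g\sum_{\lambda\in U\backslash(x+\mathfrak c^{-1}\mathfrak a)}\frac{N\mathfrak c\cdot1_{x+\mathfrak a}(\lambda)-1}{\mathrm N(\lambda)^k}\ \bigwedge_\sigma dz_\sigma,$$
where the series is defined by Hecke summation.

By uniqueness, the classes of (KS1) form a $\mathcal U$-invariant system compatible with traces. Since the lower cohomology vanishes, this system defines a class in
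$$H^{g-1}\Big(\mathcal U,\ R\varprojlim_{\mathfrak a}R\Gamma(A_{\mathfrak a}\smallsetminus A_{\mathfrak a}[\mathfrak c],\hat{\mathcal P}\otimes\Omega_{A_{\mathfrak a}}^g)\Big).$$
Apply the augmentation, and restrict to the formal neighbourhoods of the nonzero torsion points of order prime to $\mathfrak{pc}$. We obtain
$$\mathrm{Eis}\in H^{g-1}(\mathcal U,\mathrm{Hom}(\mathcal S_0,\mathcal W)),$$
where $\mathcal S_0$ is the kernel of evaluation at $0$ on $\mathcal S=C_c^\infty(\mathbb A,\mathbb Z)$.

Write $\hat A\smallsetminus0$ for the complement of the zero section in $\operatorname{Spec}W[[Y]]$. Let $o\in H^g(\mathcal U,\mathcal W)$ be the boundary of the invariant class $[0]$ in the triangle
$$\mathcal W\to R\Gamma(\hat A\smallsetminus0,\mathcal W)\to H^g_0(\mathcal W)[1-g].$$

**Lemma 3.1.** *The boundary of $\mathrm{Eis}$ for the sequence $0\to\mathcal S_0\to\mathcal S\to\mathbb Z\to0$ is $\pm(N\mathfrak c-1)\,o$.*

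*Proof.* Restrict the global class also to the punctured neighbourhood of $0$. It then takes values in the pushout $\mathcal D$ of $\mathrm{Hom}(\mathcal S,\mathcal W)\leftarrow\mathcal W\to R\Gamma(\hat A\smallsetminus0,\mathcal W)$. There is a triangle
$$\mathcal W\to\mathcal D\to\mathrm{Hom}(\mathcal S_0,\mathcal W)\oplus H_0^g(\mathcal W)[1-g].$$
The class maps to $(\mathrm{Eis},(N\mathfrak c-1)[0])$, so the boundaries of these two components add up to zero. ∎

For a character $\xi$, define
$$m_\xi(\mu)=\int_{Y^\times}\xi(y)\langle y\rangle^{-1}d\mu(y),\qquad\langle y\rangle=\mathrm N(y)|y|\in\mathbb Z_p^\times.$$
Then $m_\xi(u_*\mu)=\xi(u_{\mathfrak p})^{-1}m_\xi(\mu)$ for $u\in\mathcal U$.

**Lemma 3.2.** *Up to a unit depending only on $L$, the value of $m_1(o)$ on $u_1\wedge\dots\wedge u_g$ is $\mathrm{vol}(\mathcal O_{\mathfrak p}^\times)\det(\log u_1,\dots,\log u_g)$. The volume and the determinant are normalized by the lattice $\mathcal O_{\mathfrak p}$.*

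*Proof.* The class $[0]$ comes from the invariant generator of $\mathrm{Ext}^g_{W[[Y]]}(W,\mathcal W)$. The lower Ext groups vanish, so this generator has a unique equivariant lift. Forgetting the action of $W[[Y]]$ gives $o$. The same holds with measures replaced by locally analytic distributions, that is, by functions on the open polydisc with coordinates $t_j-1$.

The dual of the locally analytic de Rham complex of $Y$ is the Koszul complex of $\log t_1,\dots,\log t_g$. It is an equivariant resolution of the dual of the space of locally constant functions. Pull it back along the Haar measure of $Y$, which corresponds to the function equal to $1$ at the origin and $0$ at the other torsion points. Since $\log t_j$ and $t_j-1$ have the same differential at the origin, the resulting extension represents $\pm[0]$.

The de Rham complex contains the equivariant subcomplex
$$1_{Y^\times}\cdot\bigotimes_\sigma\big[\mathbb C_p\oplus\mathbb C_p\log\sigma(y)\to\mathbb C_p\,d\log\sigma(y)\big].$$
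Its extension class is the cup product of the homomorphisms $\log\circ\sigma$. Its top form is a constant unit times $\det(\sigma e_j)\langle y\rangle^{-1}dy$, where $(e_j)$ is a basis of $\mathcal O_{\mathfrak p}$. Pairing with this subcomplex gives the formula. ∎

### 3.2. The $p$-adic $L$-function and its derivatives

Let $Q$ be a finite set of places of $\mathbb A$ disjoint from $S$. Put
$$\mathbb I=\mathbb A^\times\Big/\Big(\prod_{q\in Q}L_q^\times\prod_{w\notin S\cup Q}\mathcal O_w^\times\Big).$$
For a small compact open subgroup $V\subset L_S^\times$, the group $\mathcal U$ has finitely many orbits on $\mathbb I/V$, and the stabilizer is free of rank $g-1+|Q|$. Summing its fundamental class over the orbits gives a class
$$\vartheta_{S,Q}\in H_{g-1+|Q|}(\mathcal U,C_c^\infty(\mathbb I,\mathbb Z))$$
which is independent of $V$.

Let $\partial_q$ be the class of $0\to C_c^\infty(L_q^\times)\to C_c^\infty(L_q)\to\mathbb Z\to0$. It is represented by $u\mapsto1_{\mathcal O_q}-1_{u\mathcal O_q}$, which sends a uniformizer to $1_{\mathcal O_q^\times}$. Hence
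$$\partial_q\cap\vartheta_{S,Q\cup q}=\pm\vartheta_{S\cup q,Q}.\tag{3.1}$$
For $S=\emptyset$ we define $\vartheta$ using a free complement of the roots of unity in the stabilizer. The right side of (3.1) is then multiplied by the number $w_L$ of roots of unity in $L$.

For a continuous homomorphism $l:L_q^\times\to R$ to an Artinian $W$-algebra, define as in [DS] the cocycle
$$c_l(u)=l(u)1_{u\mathcal O_q}+l\cdot(1_{\mathcal O_q}-1_{u\mathcal O_q})\in C_c^\infty(L_q,R).$$
It is linear in $l$, and $c_l(u)(0)=l(u)$. Let $\Delta$ be extension by zero at $S$, and the map $1_{a\mathcal O_w^\times}\mapsto1_{a\mathcal O_w}$ at $w\notin S\cup Q$.

For $\xi:G_L\to R^\times$ unramified outside $S\mathfrak p$ and locally trivial at $Q$, put
$$\Theta^{\mathfrak c}_{S,Q}(\xi;l)=m_\xi\Big\langle\mathrm{Eis},\ \Big(\bigcup_{q\in Q}c_{l_q}\Big)\cap\Delta(\xi^{-1}\vartheta_{S,Q})\Big\rangle.$$
The pairing is $\mathcal U$-invariant because $\xi$ is trivial on $L^\times$. With a suitable choice of signs, we have two relations.

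* Adding an unramified $w$ to $S$ multiplies $\Theta^{\mathfrak c}_{S,Q}$ by $1-\xi(w)$, because $1_{\mathcal O_w^\times}=1_{\mathcal O_w}-1_{\varpi\mathcal O_w}$.
* Taking $l_q=\mathrm{ord}_q$ gives $\Theta^{\mathfrak c}_{S,Q\smallsetminus q}$, by (3.1) and $c_{\rm ord}(\varpi)=1_{\varpi\mathcal O_q}$.

**Proposition 3.3.** *There is $\Theta_S\in\Lambda$ with $\Theta^{\mathfrak c}_{S,\emptyset}=(N\mathfrak c-\xi(\mathfrak c)^{-1})\Theta_S$ for all $\mathfrak c$. At a character $\xi$ of weight $k\geq1$,*
$$\Theta_S(\xi)=c_L\left(\frac{(-1)^{k-1}(k-1)!}{\Omega^k}\right)^g\gamma(\xi)\,L^{(S\mathfrak p)}(\xi^\circ,0),\tag{3.2}$$
*where the unit $c_L$ depends only on $L$.*

*Moreover, suppose that $\sum m_i\mathrm{Ind}_{L_i}^L\chi_i=0$ for finite-order characters $\chi_i$ unramified outside $S\mathfrak p$. Then $\prod_i\Theta_S(L_i,\chi_i\xi)^{m_i}$ is a constant unit independent of $\xi$. Factors with negative exponent are understood to be moved to the other side.*

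*Proof.* On $Y^\times$ we have $\xi(y)\langle y\rangle^{-1}=\phi(y)\mathrm N(y)^{k-1}$, with $\phi$ as in §2.1. Expand $\phi$ in additive characters. Integration of $\mathbf e(\mathrm{Tr}\,xy)\mathrm N(y)^{k-1}$ is evaluation of $\prod(\partial/\partial z_\sigma)^{k-1}$ at the $\mathfrak p$-power torsion point $x$, so (KS2) applies.

We have $\bigwedge dz_\sigma=\det(\sigma e_j)\,d\log t$. Up to a unit, this determinant converts the measure of mass one on $Y$ into the self-dual measure. Since $\xi^\circ(\lambda)=\mathrm N(\lambda)^{-k}$, the sum over $\lambda$ and over the orbits unfolds to a product of local Tate integrals. That product is (3.2) times $N\mathfrak c-\xi(\mathfrak c)^{-1}$.

These characters are Zariski dense, so the quotient $\Theta_S$ does not depend on $\mathfrak c$. By (∗) and Chebotarev's theorem, at each height-one prime some factor $N\mathfrak c-\xi(\mathfrak c)^{-1}$ is a unit. As $\Lambda$ is Cohen–Macaulay, $\Theta_S\in\Lambda$. The last assertion follows from (3.2), because $L$-functions are inductive and $\gamma$-factors are inductive up to Langlands' constants, which are roots of unity. ∎

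We call the last property the *Artin formalism*.

**Proposition 3.4 (Class number formula).** *Let $\Sigma=\{w\}\cup Q$, and let $h_\Sigma$ be the $\Sigma$-class number of $L$. Let the $l_q$ take values in $\mathbb Z/p^N$. Up to a unit depending only on $L$,*
$$w_L\Theta^{\mathfrak c}_{\{w\},Q}(1;l)\equiv\pm(N\mathfrak c-1)\,h_\Sigma\,\mathrm{vol}(\mathcal O_{\mathfrak p}^\times)\det(\log,l)\pmod{p^N}.$$
*The determinant is that of a lift $\mathcal O_{L,\Sigma}^\times/\mathrm{torsion}\to L_{\mathfrak p}\oplus\mathbb Z_p^Q$ of $(\log,l)$.*

*Proof.* By (3.1) for $S=\emptyset$, $w_L$ times our cycle is, up to sign, the boundary under $\partial_w$ of $(\bigcup c_{l_q})\cap\Delta\vartheta_{\emptyset,\Sigma}$. Move the boundary onto $\mathrm{Eis}$ and apply Lemma 3.1. This pairs $(N\mathfrak c-1)m_1(o)$ with the value of the latter cycle at $0\in\mathbb A$. That value is $\bigcup l_q$ capped with $h_\Sigma$ copies of the fundamental class of the free part of $\mathcal O_{L,\Sigma}^\times$. Now use Lemma 3.2. ∎

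## 4. Arithmetic side: Selmer complexes and regulators

### 4.1. Determinants

Let $j$ be the inclusion of the complement of $S$ in $\operatorname{Spec}\mathcal O_L[1/\mathfrak p]$. Put
$$C_S(\xi)=R\Gamma(\mathcal O_L[1/\mathfrak p],j_!R(\xi)).$$
This is the Selmer complex that is strict at $S$, relaxed at $\mathfrak p$, and unramified elsewhere. Its residual cohomology vanishes in degree $0$ because $S\neq\emptyset$, and in degree $3$ because $\mathfrak p$ is inverted. Its Euler characteristic is zero.

So $C_S$ is represented in degrees $1,2$ by a square matrix $\mathsf M$, which in the tautological case we take over $\mathbb Z_p[G][[\Gamma]]$. Set $f_S=\det\mathsf M$. Adding an unramified $w$ to $S$ multiplies $f_S$ by $1-\xi(w)$, up to a unit.

Suppose that $p^NR=0$, that $\xi$ is locally trivial at $Q$, and that $Nq\equiv1\pmod{p^N}$ for $q\in Q$. Then $H^1(L_q,R)=\mathrm{Hom}(L_q^\times,R)$ has a basis consisting of $\mathrm{ord}_q$ and a tame logarithm $\log_q$. Write
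$$l_q=X_q\,\mathrm{ord}_q+T_q\log_q.$$
Replace the unramified condition at each $q\in Q$ by $\tau_{\le1}R\Gamma(L_q,R)$. This adjoins one generator in degree one for each $q$, giving a complex $[C^1\to C^2]$. Define $f_{S,Q}$ as the determinant of
$$C^1\oplus R^Q\to C^2\oplus\bigoplus_qH^1(L_q,R),\qquad(s,a)\mapsto(ds,(s_q-a_ql_q)_q).\tag{4.1}$$
Eliminating $a$, and writing $X,T$ for diagonal matrices, we get
$$f_{S,Q}=\det\begin{pmatrix}\mathsf M&\mathsf B\\-T\mathsf A&X-T\mathsf D\end{pmatrix}.\tag{4.2}$$
The rows of $\mathsf A$ evaluate cochains at Frobenius elements. By local duality, the columns of $\mathsf B$ do the same on the dual Selmer group, up to units. The polynomial $f_{S,Q}$ is linear in each pair $(X_q,T_q)$, and it satisfies the two relations listed before Proposition 3.3.

**Lemma 4.1.** *Let $R=R'/I$. Let $\xi'$ be a lift of $\xi$ to $R'$, unramified outside $SQ\mathfrak p$, with $\xi'|_{L_q^\times}\equiv1+l_q\pmod{I^2}$. Assume that $p^NR'=0$. Then, modulo $I^{|Q|+1}$,*
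$$\Theta^{\mathfrak c}_{S\cup Q,\emptyset}(\xi')\equiv\pm\Theta^{\mathfrak c}_{S,Q}(\xi;l),\qquad f_{S\cup Q}(\xi')\equiv\mathrm{unit}\cdot f_{S,Q}(\xi;l).$$

*Proof.* For the first congruence use (3.1). Multiplication by $\xi_q'^{-1}$ turns $\partial_q$ into a cocycle for the twisted action on $C_c^\infty(L_q,R')$. After subtracting the coboundary of $1_{\mathcal O_q}$, this cocycle becomes
$$u\mapsto(\xi_q'^{-1}-1)(1_{\mathcal O_q}-1_{u\mathcal O_q})+(\xi'_q(u)^{-1}-1)1_{u\mathcal O_q}.$$
It takes values in $I$ and equals $-c_{l_q}$ modulo $I^2$. Take the cup product over $q$.

For the second, $R\Gamma(L_q,\xi')$ is a Koszul complex $R'\to R'^2\to R'$. Its differentials vanish modulo $I$, and the first is $l_q$ modulo $I^2$. Form the cone defining $C_{S\cup Q}(\xi')$, and cancel its term in degree three, which is possible because $H^3=0$. The remaining square matrix has $|Q|$ columns with entries in $I$, congruent to the $l_q$ modulo $I^2$. Its other columns reduce modulo $I$ to the other columns of (4.1). ∎

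### 4.2. Kolyvagin primes

Fix a nonprincipal ultrafilter on the positive integers $N$. Let $M/L$ be finite Galois, and let $K_N$ be the $N$-th layer of $K_\infty$. A *Kolyvagin prime* for $M/L$ is a sequence $q=(q_N)$ of primes of $L$, taken modulo the ultrafilter, such that $q_N$ splits completely in $MK_N(\mu_{p^N})$. Put $M_\infty=MK_\infty(\mu_{p^\infty})$.

For a finite set $Q$ of Kolyvagin primes, perform the preceding constructions at stage $N$ modulo $p^N$ and $\Gamma^{p^N}$, and pass to the limit along the ultrafilter. Elements of $\mathbb Z_p$ have limits in $\mathbb Z_p$. Elements of $W$ have limits in the ring $W^*$ of Witt vectors of the ultrapower of $\bar{\mathbb F}_p$. Put $\Lambda^*=W^*[G][[\Gamma]]$, which is faithfully flat over $\Lambda$. We obtain polynomials $\Theta^{\mathfrak c}_{S,Q}$ and $f_{S,Q}$ in $\Lambda^*[X,T]$.

"Bounded" will mean bounded independently of $N$. Groups of bounded exponent disappear when $p$ is inverted in the limit.

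Choose $\tau\in G_{MK_\infty}$ whose cyclotomic character $\kappa(\tau)$ is not $1$. Then $\kappa(\tau)-1$ kills the kernel of $M^\times/p^N\to M_\infty^\times/p^N$. So Kummer theory over $M_\infty$ holds up to bounded error.

**Lemma 4.2.** *Given $Q$, there are an integer $a\ne0$ and finitely many sequences of primes $r$, each with nontrivial limiting Frobenius in $\Gamma$, with the following property. At stage $N$, every family $(a\,l_q)_{q\in Q}$ is the localization of a homomorphism $G_L\to\mathbb Z/p^N$ unramified outside $Q$ and the primes $r$.*

*Proof.* A bounded number of elements $\sigma_i\in G_{M_\infty}$ have Kummer characters generating a subgroup of bounded index in $\mathrm{Hom}(\mathcal O_{L,Q}^\times,\mathbb Z/p^N)$. Fix $\sigma\in G_{L(\mu_{p^\infty})}$ with nontrivial image in $\Gamma$. Choose the primes $r$ with Frobenius elements close to $\sigma$ and to the $\sigma\sigma_i$.

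On $\mathcal O_{L,Q}^\times$, a bounded multiple of $\sum l_q$ is then cancelled by a combination of the $\log_r$. This defines a character of a subgroup of the idèle class group whose index divides the class number $h_L$. Compose it with the $h_L$-th power map. ∎

Apply the lemma to each $\mathrm{ord}_q$ and each $\log_q$, with zero at the other primes of $Q$. This gives global homomorphisms $\eta_q$ and $\eta_q'$. We call
$$\xi\prod_q(1+X_q)^{\eta_q}(1+T_q)^{\eta_q'}$$
the *universal twist*. By Lemma 4.1, its two functions $\Theta^{\mathfrak c}$ and $f$ begin in degree $|Q|$, with terms $\Theta^{\mathfrak c}_{S,Q}$ and $f_{S,Q}$. This holds up to units and the non-zero-divisor $a^{|Q|}\prod_r(1-\xi(r))$.

Taking these terms in Proposition 3.3, and repeating its argument for integrality, we obtain:

**Corollary 4.3.** *The polynomial $\Theta_{S,Q}=(N\mathfrak c-\xi(\mathfrak c)^{-1})^{-1}\Theta^{\mathfrak c}_{S,Q}$ is independent of $\mathfrak c$ and lies in $\Lambda^*[X,T]$. It satisfies the Artin formalism once the variables of all primes above a given $q$ are identified.*

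The polynomials $f_{S,Q}$ satisfy $f_{S,Q}(M,\xi)=\mathrm{unit}\cdot\prod_{\chi}f_{S,Q}(L,\chi\xi)$ for abelian $M/L$, by Shapiro's lemma.

**Lemma 4.4.** *Suppose that $S$ contains the primes above $\bar{\mathfrak p}$. Let $\mathfrak q$ be a height-one prime of $\mathbb Z_p[G][[\Gamma]]$ that is not the kernel of a finite-order character. Then $f_{S,Q}\not\equiv0\pmod{\mathfrak q}$ for some $Q$.*

*Proof.* Work over the residue field at $\mathfrak q$. The character $\xi$ has infinite order on the decomposition groups at $S$. Together with (∗), this shows that $\ker\mathsf M$ embeds in $H^1(L,\xi)$ and that the dual of $\operatorname{coker}\mathsf M$ embeds in $H^1(L,\xi^{-1}(1))$. Both characters are nontrivial and factor through the abelian extension $M_\infty/L$, so both spaces restrict injectively to $G_{M_\infty}$.

Let $n$ be their common dimension. A group is not a union of two proper subgroups. We can therefore choose, one at a time, $n$ elements of $G_{M_\infty}$ at which evaluation is an isomorphism on both spaces. Take $Q$ with these limiting Frobenius elements. In (4.2) put $X_q=1$ and $T_q=t$. The coefficient of $t^n$ is a nonzero multiple of the determinant of $\mathsf{BA}:\ker\mathsf M\to\operatorname{coker}\mathsf M$, and so is nonzero. ∎

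### 4.3. Regulator polynomials

Here $G=\mathrm{Gal}(M/L)$ may be nonabelian. Let $V$ be the limit of the groups $\mathcal O_{M,Q}^\times/p^N$, with $p$ inverted. Put $V'=M_{\mathfrak p}^0\oplus\mathbb Q_p[G]^Q$, where $M_{\mathfrak p}^0$ is the kernel of the trace to $\mathbb Q_p$. Since $Q$ splits in $K_N$, we have an equivariant map
$$r_Q=(\log,l):V\to V'$$
between isomorphic representations. For a representation $\rho$ of $G$, let $R_Q(L,\rho)$ be its determinant on $\mathrm{Hom}_G(\rho,V)$.

This polynomial is defined up to a nonzero constant, and we write $\propto$ for equality up to such a constant. It satisfies the Artin formalism. For a linear character $\chi$, the coefficient of $X_q$ in $R_Q(L,\chi)$ is $R_{Q\smallsetminus q}(L,\chi)$. When we factor these polynomials, we set every $T_q=1$.

**Lemma 4.5.** *Every $Q$ is contained in a set for which all $R_Q(L,\rho)$ are nonzero, and the $R_Q(L,\chi)$ for linear $\chi$ are absolutely irreducible and pairwise nonproportional.*

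We call such a set *generic*.

*Proof.* Let $q_0$ be a new Kolyvagin prime, and choose a prime of $M$ above it. It determines the functional $b=\log_{q_0}\in V^*$. It also determines the vector $c=r_Q(u_0)\in V'$, where $u_0\in M^\times\otimes\mathbb Q$ has that prime as its divisor. The vector $c$ does not depend on $X$, and it is well defined modulo the image of $\mathcal O_M^\times\otimes\mathbb Q_p$.

Now $b$ is a Frobenius element in the Kummer extension of the $Q$-units, and $c$ is a Frobenius element in the ray class field of conductor $\mathfrak p^\infty Q$. Over $M_\infty$, the element $\tau$ acts on the first Galois group by $\kappa(\tau)$ and on the second trivially. The two extensions are therefore independent up to bounded error. By Chebotarev's theorem, $(b,c)$ can be any element of some open subgroup of $V^*\times V'$, with $c$ taken modulo units.

Adding $q_0$ borders the matrix of $r_Q$. To first order in $1/X_{q_0}$, the Schur complement perturbs $r_Q$ by the map $x\mapsto\sum_{s\in G}b(s^{-1}x)\,sc$. Such maps span $\mathrm{Hom}_G(V,V')$, and $\ker r_Q\simeq\operatorname{coker}r_Q$ over the field of rational functions in $X$. So a general $(b,c)$ lowers the corank if it is positive. After finitely many steps all $R_Q(L,\rho)$ are nonzero. After one more step they are nonconstant.

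For linear $\chi$, adding a last prime gives
$$R_{Q\cup q_0}(L,\chi)=R_Q(L,\chi)\,(X_{q_0}+d_\chi-\Phi_\chi),\qquad\Phi_\chi=b_\chi r_{Q,\chi}^{-1}c_\chi,$$
with a constant $d_\chi$. The matrix $r_{Q,\chi}^{-1}$ has a pole along each irreducible factor of $R_Q(L,\chi)$. For general $(b,c)$ so does $\Phi_\chi$, and $\Phi_\chi-\Phi_{\chi'}$ is nonconstant for $\chi\ne\chi'$. Changing $c$ by a unit changes $\Phi_\chi$ only by a constant.

The polynomial $R_Q(L,\chi)$ has degree at most one in each variable, so it is squarefree. Hence $R_{Q\cup q_0}(L,\chi)$ is linear in $X_{q_0}$ with coprime coefficients, and is irreducible. The roots in $X_{q_0}$ are different for different $\chi$. ∎

Let $\chi$ have finite order and be unramified outside $S\mathfrak p$. Call $S$ *minimal* for $\chi\ne1$ if $\chi$ is nontrivial on each decomposition group at $S$. Call $S$ minimal for $\chi=1$ if $|S|=1$.

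Write $\Theta_Q(L,\chi)$ for the value of $\Theta_{S,Q}$ at $\chi$, with $S$ minimal. Up to a nonzero constant it does not depend on $S$. These values satisfy the Artin formalism up to nonzero constants, because the Euler factors retained at a minimal set vanish only for $\chi=1$, and then to order one in the variable of $\Gamma$.

**Lemma 4.6.** *Let $S$ be minimal for $\chi$.*

1. *We have $f_{S,Q}(\chi)\propto R_Q(L,\chi)$.*
2. *We have $\Theta_Q(L,1)\propto R_Q(L,1)$.*
3. *If the $l_q$ are surjective onto $\mathbb Z_p$ and $R_Q(L,1)(l)\ne0$, then $\Theta_{S,Q}(1;l)\doteq f_{S,Q}(1;l)$.*

*Proof.* (1) Take $M$ to be the field cut out by $\chi$. By class field theory, the kernel of (4.1) at $\chi$ is, in the limit, dual to the $\chi$-part of the cokernel of $(\log,l)$ on the $(S\cup Q)$-units. For $\chi\ne1$, the primes in $S$ contribute nothing. For $\chi=1$, the single prime in $S$ contributes an element whose logarithm has nonzero trace. So the kernel is dual to the $\chi$-part of $\operatorname{coker}r_Q$. The two polynomials therefore have the same zeros over $\bar{\mathbb Q}_p$. Being multilinear, they are proportional.

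(2) This follows from Proposition 3.4, using the same element to split off the trace.

(3) Put $\Sigma=S\cup Q$. The kernel of (4.1) modulo $p^N$ is the group of $\mathbb Z/p^N$-valued characters of an extension of $\mathrm{Cl}_\Sigma$ by $(\mathcal O_{\mathfrak p}^\times\times(\mathbb Z/p^N)^Q)/\mathcal O_{L,\Sigma}^\times$. So $f_{S,Q}(1;l)$ has the valuation of $h_\Sigma$ times the index of the closure of the $\Sigma$-units. That index is $\doteq w_L^{-1}\mathrm{vol}(\mathcal O_{\mathfrak p}^\times)\det(\log,l)$. Compare with Proposition 3.4. ∎

## 5. Proof of the main conjecture

**Proposition 5.1.** *For every $L$, every finite-order $\chi$, and every set $Q$ of Kolyvagin primes for $L(\chi)/L$, we have $\Theta_Q(L,\chi)\propto R_Q(L,\chi)$.*

*Proof.* **Step 1: a permutation.** Let $M/L$ be abelian with group $G$. The Artin formalism and Lemma 4.6(2), applied over $M$, give
$$\prod_{\chi\in\hat G}\Theta_Q(L,\chi)\propto\prod_{\chi\in\hat G}R_Q(L,\chi).\tag{5.1}$$
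Let $Q$ be a generic set as constructed in Lemma 4.5, with last prime $q_0$. The coefficient of $X_{q_0}$ in $\Theta_Q(L,\chi)$ is $\Theta_{Q\smallsetminus q_0}(L,\chi)$. This is nonzero by (5.1) for $Q\smallsetminus q_0$.

Thus (5.1) has $|G|$ nonconstant factors on the left and $|G|$ distinct irreducible factors on the right. So there is a unique permutation $\chi\mapsto\chi^\sharp$ of $\hat G$ with
$$\Theta_Q(L,\chi)\propto R_Q(L,\chi^\sharp).$$
Taking coefficients gives the same relation for all subsets of $Q$. Any two sets lie in a common generic set, so the permutation is independent of $Q$ and the relation holds for all $Q$. By uniqueness it is also independent of $M$.

Taking $M=L(\chi)$, we find $\chi^\sharp=\chi^{a(L,\chi)}$ with $a(L,\chi)\in(\mathbb Z/m)^\times$, where $m$ is the order of $\chi$. We must show that $a(L,\chi)=1$.

**Step 2: abelian restriction.** Let $L'/L$ be abelian, and suppose that $\chi$ still has order $m$ over $L'$. Put $a=a(L',\chi)$. The Artin formalism gives
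$$\prod_\eta R_Q(L,(\chi\eta)^\sharp)\propto\prod_\eta R_Q(L,\chi^a\eta),$$
where $\eta$ runs over the characters of $\mathrm{Gal}(L'/L)$. For generic $Q$, this forces $\chi^\sharp=\chi^a\eta$ for some $\eta$. Restricting to $L'$ gives $a(L,\chi)=a(L',\chi)$.

**Step 3: the field $K$.** We use two known results for $L=K$.

* On the branch of each finite-order character, $f_S$ divides $\Theta_S$ after inverting $p$. This is the Euler system divisibility in the main conjecture for elliptic units [Ru, JLK].
* For finite abelian $M/K$, the Galois group of the maximal abelian pro-$p$ extension of $MK_\infty$ unramified outside $\mathfrak p$ is finitely generated over $\mathbb Z_p$ [Gi, OV]. Thus $f_S$ has $\mu$-invariant zero on each branch.

Consider the universal twist of the branch of $\chi$ at stage $N$. Its coefficient ring is $W[\chi][G_N][[\Gamma]]$ for a $p$-group $G_N$. By the second result we may perform Weierstrass division of $\Theta$ by $f$. By the first, the remainder vanishes at each character of $G_N$, so it is zero.

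Pass to the limit and take the terms of degree $|Q|$. We find that $\Theta_{S,Q}$ is $f_{S,Q}$ times an element of $W^*[\chi][[\Gamma]]$. Specialize at $\chi$, with $S$ minimal and $Q$ generic. Lemma 4.6(1) gives $a(K,\chi)=1$.

**Step 4: the general case.** Let $M$ be the Galois closure of $L(\chi)$ over $K$. Choose a character $\chi_0$ of $G_K$ of order $m$ whose field is linearly disjoint from $M$. On the field cut out over $L$ by $\chi\chi_0^{-1}$, the characters $\chi$ and $\chi_0$ agree and have order $m$. Step 2 gives $a(L,\chi)=a(L,\chi_0)$.

Put $a=a(M,\chi_0)$. By Step 2, $a(M^C,\chi_0)=a$ for every cyclic $C\subset\mathrm{Gal}(M/K)$. Let $B$ be $K$ or $L$. Artin's theorem gives a relation $n\cdot1=\sum n_C\mathrm{Ind}_C1$ on $\mathrm{Gal}(M/B)$ with $n>0$. Twist it by $\chi_0$ and apply the Artin formalism to both $\Theta$ and $R$, with $Q$ generic for $M(\chi_0)/B$. All factors are nonzero, and we get
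$$\Theta_Q(B,\chi_0)^n\propto R_Q(B,\chi_0^a)^n.$$
Thus $a(L,\chi_0)=a=a(K,\chi_0)=1$. ∎

*Proof of Theorem 1.2.* The Euler factors are non-zero-divisors, so we may assume that $S$ contains the primes above $\bar{\mathfrak p}$.

The set $S$ is minimal for all but finitely many finite-order characters of $G\times\Gamma$. At those characters, $\Theta_{S,Q}$ and $f_{S,Q}$ are proportional, by Proposition 5.1 and Lemma 4.6(1). By Zariski density, the $2\times2$ minors of their coefficient vectors vanish in $\Lambda^*$.

For large $Q$, the polynomial $f_{S,Q}$ is nonzero on every branch, by Lemma 4.4. Hence
$$\Theta_{S,Q}=u\,f_{S,Q}$$
for some $u$ in the total ring of fractions of $\Lambda^*$. Taking coefficients shows that the same $u$ works for all $Q$, including $Q=\emptyset$.

By Lemma 4.4, $u$ is integral at each height-one prime that is not the kernel of a finite-order character. This includes the primes above $p$. At the kernel of a finite-order $\chi$, replace $S$ on that branch by a minimal set, which does not change $u$. Then $f_{S,Q}(\chi)\ne0$ for generic $Q$, so $u$ is integral there too. As $\Lambda^*$ is Cohen–Macaulay, $u\in\Lambda^*$.

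By the Artin formalism, the norm of $u$ to $W^*[[\Gamma]]$ is a unit times the corresponding element $u_M$ for the field $M$ and the trivial group. Lemma 4.6(3) over $M$ shows that $u_M$ has unit constant term. So $u$ is a unit. The equality of ideals descends to $\Lambda$ by faithful flatness. ∎

# Part 2. The formula in analytic rank one

Now $L=FK$, and $E$, $S_0$, $S$ are as in §2.2. We enlarge $S_0$ so that $\mathcal O_{F,S_0}$ has trivial class group.

## 6. Arithmetic side: tame heights

A *tame sequence* consists, for each $N$, of a prime $\ell\notin S_0$ of $F$ and a surjection $\eta:G_F\to\mathbb Z/p^N$ that is unramified outside $\ell$ and locally trivial at $S_0$. Such an $\eta$ is totally ramified at $\ell$. It exists whenever $\ell$ splits in $F(\mu_{p^N},(\mathcal O_{F,S_0}^\times)^{1/p^N})$. Write $k_\ell$ for the residue field and $q=\#k_\ell$.

For quantities depending on $N$, the notation $a\equiv b$ means that $v_p(a-b)\geq N-O(1)$.

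Let $B/F$ be an abelian variety with good reduction outside $S_0$. Let $y\in B^\vee(F)$, and let $x\in B(F)$ have trivial image in the $p$-adic completion of $B(F_\ell)$. The Kummer class of $x$ then has a unique trivialization at $\ell$, and $\eta$ can be trivialized at $S_0$. So the triple cup product has compact support on $\operatorname{Spec}\mathcal O_F[1/S_0\ell]$, and we put
$$h_\eta(x,y)=\mathrm{Tr}(\eta\cup x\cup y).$$
The choices at $S_0$ do not matter, because local Kummer classes are orthogonal.

The pairing is functorial in $B$, and we extend it linearly. If the $p$-part of $\#E(k_\ell)$ is bounded, then $h_\eta$ is defined up to $\equiv$ on each fixed element of $E(F)^{\otimes2}\otimes\mathbb C$. We write $h_\infty$ for the Néron–Tate pairing. Over a finite extension $H/F$, both pairings are defined through Weil restriction.

Let $X/H$ be a smooth projective curve. Assume that $H/F$ is unramified and $X$ has a smooth model outside $S_0$. Let $D_1,D_2$ be divisors of degree zero on each geometric component, with supports that are disjoint, and remain so modulo the primes $\lambda\mid\ell$.

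They define a mixed extension $\mathbb E$ with graded pieces $\mathbb Z_p(1)$, $T_p\mathrm{Jac}(X)$, $\mathbb Z_p$ (see [Ne]). Write its Galois action as
$$\begin{pmatrix}\kappa&b&c\\0&\rho&a\\0&0&1\end{pmatrix},$$
where $a$ and $b$ are the Kummer cocycles of $D_1$ and $D_2$. Suppose that $a$ is trivial at each $\lambda\mid\ell$. Pulling back along the resulting splitting gives a class $[\mathbb E]_\lambda\in H^1(H_\lambda,\mathbb Z_p(1))$.

For $v\notin S_0$, put $i_v=\sum_{w\mid v}f(w/v)(D_1\cdot D_2)_w$. The contribution of $v$ to $h_\infty(D_1,D_2)$ is $-i_v\log Nv$.

**Lemma 6.1.** *With a fixed sign,*
$$\pm h_\eta(D_1,D_2)\equiv\sum_{v\notin S_0\cup\{\ell\}}i_v\,\eta(v)+\sum_{\lambda\mid\ell}\eta\big(N_{H_\lambda/F_\ell}[\mathbb E]_\lambda\big).$$
*The last sum vanishes if the reduction of $D_2$ at each $\lambda$ is divisible by $p^N$ as a divisor.*

*Proof.* Away from the places where the divisors meet, the cochain $c$ trivializes $b\cup a$. Hence the triple product is the boundary of the local classes $\eta\cup[\mathbb E]_w$, and its trace is the sum of their invariants. The places above $S_0$ contribute zero. At a good place $w$, the valuation of $[\mathbb E]_w$ is the intersection number [Ne].

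At $\lambda$, the representation $\mathbb E$ is that of the special fibre. There $[\mathbb E]_\lambda$ is additive in the reduction of $D_2$, which gives the last assertion. ∎

**Lemma 6.2.** *Let $\mathbf x\in E(F)^{\otimes2}\otimes\mathbb C$ have nonzero symmetric part, and let $H/F$ be finite Galois. For $S_0$ large enough, there is a tame sequence such that $\ell$ splits in $H$, and both $\#E(k_\ell)$ and $h_\eta(\mathbf x)$ have bounded valuation.*

*Proof.* We may assume that $H\supset L$. Write $\mathbf x=\sum x_{ij}P_i\otimes P_j$ in a basis of $E(F)$ modulo torsion. Choose a mixed extension for each pair $(P_i,P_j)$, and put its ramified places in $S_0$. For $s\in G_F$ with $\det(1-\rho(s))\ne0$, set
$$\mathfrak h(s)=\sum x_{ij}\big(c_{ij}(s)+b_j(s)(1-\rho(s))^{-1}a_i(s)\big).$$
The expression in parentheses at $s=\mathrm{Frob}_\ell$ computes the unramified class $[\mathbb E_{ij}]_\ell$. So Lemma 6.1 gives $h_\eta(\mathbf x)\equiv\mathrm{unit}\cdot\mathfrak h(\mathrm{Frob}_\ell)$.

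Put $H'=H(\mu_{p^\infty},(\mathcal O_{F,S_0}^\times)^{1/p^\infty})$. By Chebotarev's theorem, it suffices to find $s\in G_{H'}$ with $\det(1-\rho(s))\ne0$ and $\mathfrak h(s)\ne0$.

The maximal abelian subextension of $H'/H$ is finite over $H(\mu_{p^\infty})$. So $\xi_E$ has infinite order on $G_{H'}$. Choose $s_0\in G_{H'}$ with $\xi_E(s_0)\ne1$. Its eigenvalues on $T_pE$ are $\xi_E(s_0)^{\pm1}$.

For $s_1,s_2\in G_{H(E[p^\infty])}$, the commutator $[s_1,s_2]$ lies in $G_{H'}$. Multiplying $s_0$ by it leaves $\rho$, $a_i$ and $b_j$ unchanged. It adds to $\mathfrak h$ the quantity
$$\pm\sum(x_{ij}+x_{ji})\langle a_i(s_1),a_j(s_2)\rangle_{\rm Weil}.$$
The $P_i$ are independent over $\mathcal O_K$. So by [Ri], the tuples $(a_i(s_1))_i$ fill an open subgroup of a power of $T_pE$. The added quantity can therefore be made nonzero. ∎

## 7. Analytic side: a tame Gross–Zagier formula

Given a tame sequence, view the characters $\nu$ of $\mathbb Z/p^N$ as characters of $G_F$. Call a function $\Phi(\nu)$ *bounded* if $\Phi(\nu)=\sum_ja_j\nu(j)$ with $v_p(a_j)\ge-O(1)$. In that case put $d\Phi=\sum_ja_jj$. This is defined up to $\equiv$ and satisfies the Leibniz rule.

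Since $\nu$ is trivial at $S_0$, formula (3.2) reads
$$\Theta_{S\cup\ell}(\xi_E\nu)=c_L\,e_S\,L^{(\ell)}(E,\nu,1).\tag{7.1}$$
So $L^{(\ell)}(E,\nu,1)$ is bounded.

**Theorem 7.1.** *There are a tensor $\mathbf x\in E(F)^{\otimes2}\otimes\mathbb C$ with $h_\infty(\mathbf x)\ne0$ and a finite Galois extension $H/F$ with the following property. Let $S_0$ be large enough, and take a tame sequence such that $\ell$ splits in $H$ and $\#E(k_\ell)$ has bounded valuation. Then*
$$dL^{(\ell)}(E,\cdot\,,1)\equiv\pm\frac{\#E(k_\ell)}{q}\cdot\frac{L'(E,1)}{h_\infty(\mathbf x)}\cdot h_\eta(\mathbf x).$$

### 7.1. Rankin–Selberg data

A quadratic character of $F$ that is trivial at the bad places and nontrivial at exactly one real place changes the root number of $E$. By [FH, Theorem B], there is therefore a quadratic character $\mu$ with $L(E^\mu,1)\ne0$. Theorem 1.2 and (3.2) show that $H^1(C_S(\xi_{E^\mu}))=0$ for large $S$. Hence $E^\mu(F)$ is finite.

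The character $\mu\circ N_{L/F}$ is trivial on $\mathbb A_F^\times$, so it equals $\chi/\chi^c$ for a finite-order Hecke character $\chi$ of $L$. Let $\psi$ be the Hecke character of $E$. Let $\pi$ be the weight-two cuspidal representation of $\mathrm{GL}_2(\mathbb A_F)$ induced from $\psi\chi^{-1}$. Its central character is $\chi^{-1}|_{\mathbb A_F^\times}$, and
$$L(s-\tfrac12,\pi_L\otimes\chi)=L(E,s)L(E^\mu,s).$$

Let $\mathbb B$ be the incoherent quaternion algebra attached to $(\pi,\chi)$. For a Schwartz function $\phi$ on $\mathbb B\times\mathbb A_F^\times$, the analytic kernel $I(s)$ of [YZZ] is the integral against $\chi$ of the theta–Eisenstein series
$$\sum_{\gamma\in P^1(F)\backslash\mathrm{SL}_2(F)}\ \sum_{(x,u)\in L\times F^\times}\delta(\gamma g)^s\,r(\gamma g)\phi(x,u).$$
Here $r$ is the Weil representation, and $\delta=|a/d|^{1/2}$ in the Iwasawa decomposition. An idèle $t$ of $L$ acts by $(x,u)\mapsto(t^{-1}x,N_{L/F}(t)u)$.

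We use the following results of [YZZ]. They hold for a suitable $\phi$ satisfying the degeneracy assumptions of §5.2 there. Those assumptions leave $\phi_v$ arbitrary at all but two split places. Let $\lambda$ denote the Petersson product with a suitable form in $\pi$.

**(Y1)** [§§2.3, 5.2] The value $\lambda(I(s))$ is a product of local integrals, all nonzero at $s=0$. At an unramified place the integral is $L_v(E,1+\frac s2)L_v(E^\mu,1+\frac s2)/L_v(1+s,\omega_{L/F})$.

**(Y2)** [§§3.4–3.6, Theorem 3.21] The generating series $Z$ of Hecke correspondences on the Shimura curve $X$ acts on $J=\mathrm{Jac}(X)$ as a holomorphic cusp form. Let $P_\chi$ be the $\chi$-weighted sum of CM points. Then $\lambda(I'(0))$ is a nonzero normalizing constant times the Néron–Tate pairing of $\lambda(Z)P_\chi$ and $P_{\chi^{-1}}$, both made of degree zero by the Hodge class.

**(Y3)** [§§5.2, 6.1, 7.2, 8.4, Theorem 7.8] Consider a nonconstant Fourier coefficient, at a diagonal matrix, with corresponding Hecke correspondence $Z_y$.

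* The constant terms of the Eisenstein series do not contribute to it.
* The divisor $Z_yP_\chi$ has degree zero on each component. It is disjoint from the CM points indexed by the idèles of $L$, also modulo every good place split in $L$.
* Let $v$ be a good nonsplit place. The part of this coefficient of $I'(0)$ in which the derivative falls on the Whittaker integral at $v$ equals $-i_v\log Nv$, for the divisors $Z_yP_\chi$ and $P_{\chi^{-1}}$, times the constant of (Y2).

We remove the Hodge class as follows. At a further good split place $v$, put $\mathbf t=T_v^n-(Nv+1)^n$ with $n$ sufficiently divisible. This operator kills the degrees on all components, and it acts on $\pi$ by a nonzero scalar. Apply it to $\phi_v$, and move it onto the second divisor by the projection formula.

On the finite-dimensional space of holomorphic weight-two forms of our level and central character, $\lambda$ is a finite linear combination of nonconstant Fourier coefficients. Let $y_i$ be their indices and $c_i$ the weights. Put
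$$D_1=\sum c_iZ_{y_i}P_\chi,\qquad D_2=\mathbf tP_{\chi^{-1}}.$$
Let $H/F$ be a finite Galois extension containing $L$, over which these CM points are defined and $\chi$ and $\mu$ are trivial.

The class of $D_1$ lies in the part of $\mathrm{Res}_{H/F}J$ whose Tate module is a sum of copies of $V_\pi\otimes\mathrm{Ind}\chi\simeq V(E)\oplus V(E^\mu)$. By Faltings' theorem, this class is a linear combination of images of points of $E(F)$ and $E^\mu(F)$. The latter group is finite. So there is a tensor $\mathbf x\in E(F)^{\otimes2}\otimes\mathbb C$ such that $h(D_1,D_2)=h(\mathbf x)$ for each of our functorial pairings $h$. By (Y1) and (Y2), $h_\infty(\mathbf x)\ne0$.

Put in $S_0$ all places where any of these data are ramified or nonstandard. None of the data depend on $N$.

### 7.2. Proof of Theorem 7.1

**Step 1: a family of kernels of fixed level.** Identify $\mathbb B_\ell$ with $M_2(F_\ell)$ so that $L_\ell$ is diagonal. Let $\mathbf e_\ell$ be the additive character at $\ell$, and put
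$$h=\begin{pmatrix}1&\varpi^{-1}\\0&1\end{pmatrix},\qquad\phi_\ell=(q-1)^2\,1_{hM_2(\mathcal O_\ell)h^{-1}\times\mathcal O_\ell^\times}.$$
This function is invariant under $r(\mathrm{GL}_2(\mathcal O_\ell))$.

At $v\neq\ell$, replace $\delta^s$ by $\nu(a/d)$. At $\ell$, replace the section by
$$\int_{F_\ell^\times}\left(\int_{F_\ell}r(g)\phi_\ell\Big(x+\begin{pmatrix}0&b\\0&0\end{pmatrix},u\Big)\mathbf e_\ell(bz)\,db\right)\nu(z^2/u)\,|z|\,d^\times z,\tag{7.2}$$
with $\mathrm{vol}(\mathcal O_\ell^\times)=1$. Under the Borel subgroup, (7.2) transforms like the original section with $\nu(a/d)$ in place of $\delta^s$. It is right invariant under $\mathrm{GL}_2(\mathcal O_\ell)$. For $\nu=1$, it equals $(1-q^{-1})^{-1}r(g)\phi_\ell(x,u)$ by Fourier inversion.

Let $I^*(\nu)$ be the resulting kernel multiplied by $L^{(\ell)}(1,\omega_{L/F}\nu^2)$. It is defined by analytic continuation along $\nu|\cdot|^s$. It is a holomorphic form of weight two, whose level and central character do not depend on $\ell$ or $\nu$.

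**Step 2: the Petersson product.** Only the local integral at $\ell$ is new. Take $\mathrm{Re}(s)$ large, and first restrict $z$ to a set of fixed valuation, so that the integral over $b$ has compact support.

The local Shimizu integral [YZZ, §2.2] turns the standard function into a spherical matrix coefficient. It therefore turns $\phi_\ell$ into $(q-1)^2$ times the matrix coefficient of the spherical vectors translated by $h$. We must integrate this coefficient over the matrices $\left(\begin{smallmatrix}x&b\\0&1\end{smallmatrix}\right)$ against $\mathbf e_\ell(bz)\nu(z^2x)|z|$.

In the Kirillov model the two vectors are $W_0(y)\mathbf e_\ell(\pm y/\varpi)$, with $W_0$ spherical. Fourier inversion in $b$ leaves the product of their Mellin transforms:
$$\prod_\pm(q-1)\int W_0(y)\mathbf e_\ell(\pm y/\varpi)\nu(y)\,d^\times y.$$
The same calculation with the standard function gives the unramified value, which fixes the normalization. At our finite-order $\nu$, the product equals
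$$Z_\ell(\nu)=\prod_\pm\sum_{u\in k_\ell^\times}\nu(u)\big(\mathbf e_\ell(\pm u/\varpi)+L_\ell(E,1)-1\big).$$
So $Z_\ell$ is bounded and $Z_\ell(1)\equiv1$. By (Y1),
$$\lambda(I^*(\nu))=C_1\,Z_\ell(\nu)\,L^{(\ell)}(E,\nu,1)\,L^{(\ell)}(E^\mu,\nu,1),\tag{7.3}$$
with $C_1\ne0$ independent of $N$ and $\nu$.

**Step 3: Fourier coefficients.** The constant terms of the Eisenstein series are killed by local factors in $S_0$, where $\nu$ is trivial. So each coefficient of $I^*(\nu)$ that occurs in $\lambda$ is a finite sum of products of normalized local Whittaker integrals with nonzero index $a$. We check that these products are bounded.

* At $v\notin S_0\cup\{\ell\}$, the factor is a Laurent polynomial in $\nu(v)$ with $p$-integral coefficients.
* At finite $v\in S_0$, the factor does not depend on $\nu$. It is a torus orbital integral of one of finitely many fixed Schwartz functions, so its denominator is bounded uniformly in $a$.
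* The archimedean factor is a fixed constant or zero.
* At $\ell$, partial Fourier transform shows that the Whittaker integral of (7.2) is the integral of $\phi_\ell\cdot\nu(uc^2)\,d^\times c$ over the off-diagonal entries $(b,c)$ with $-ubc=a$. The integral against $\chi$ averages this over $(t_1,t_2)\in\mathcal O_{L,\ell}^\times$. The integrand depends on $c$ and $t_1/t_2$ only modulo $1+\varpi\mathcal O_\ell$. So the factor $(q-1)^2$ in $\phi_\ell$ clears both denominators.

The rest of the integral against $\chi$ is a fixed finite sum.

Since $\mathbb B$ is incoherent, each nonzero product has a factor at a finite nonsplit place $v$ that vanishes at $\nu=1$. If $v\in S_0$, that factor vanishes for all $\nu$. Otherwise only that factor gets differentiated. Hence
$$d\lambda(I^*)\equiv\sum_vn_v\,\eta(v),$$
where $v$ runs over the good nonsplit places, and $n_v$ collects the derivatives at $\nu=1$ with respect to $\nu(v)$. The same numbers govern the complex derivative: the $v$-part of $\frac d{ds}I^*(|\cdot|^s)$ at $s=0$, in these Fourier coefficients, is $-n_v\log Nv$.

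**Step 4: heights.** On the geometric side, $\phi_\ell$ replaces each CM point $[t]$ in $D_1$ and $D_2$ by $\sum_{t'}[tt'h]$. Here $t'$ runs over the $q-1$ classes of $\mathcal O_{L,\ell}^\times/(\mathcal O_\ell+\varpi\mathcal O_{L,\ell})^\times$. Call the new divisors $D_1^\ell$ and $D_2^\ell$.

By the usual norm relation for CM points of conductor $\ell$, they are defined over $H$. The class of $D_1^\ell$ is an integral multiple of that of $D_1$, and the associated tensor is $\beta\mathbf x$ for a scalar $\beta$.

By (Y2) and (Y3), there is a single constant $C_0\neq0$, independent of $N$, such that
$$\frac d{ds}\lambda(I^*(|\cdot|^s))\Big|_{s=0}=C_0\,\beta\,h_\infty(\mathbf x),\qquad n_v=C_0\,i_v(D_1^\ell,D_2^\ell).\tag{7.4}$$
Also $i_v=0$ at the good split places.

Inertia above $\ell$ permutes the $q-1$ points $[tt'h]$ transitively, so they have the same reduction. The reduction of $D_2^\ell$ is therefore divisible by $q-1$, and hence by $p^N$. Lemma 6.1 now gives
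$$d\lambda(I^*)\equiv\pm C_0\,\beta\,h_\eta(\mathbf x).\tag{7.5}$$

**Step 5: comparison.** Put $\epsilon_\ell=\#E(k_\ell)/q$. It equals both $L_\ell(E,1)^{-1}$ and $L_\ell(E^\mu,1)^{-1}$. Step 2 and (7.4) give
$$C_0\,\beta\,h_\infty(\mathbf x)=C_1Z_\ell(1)\,\epsilon_\ell^2\,L'(E,1)L(E^\mu,1).$$
Since $L(E,1)=0$, the Leibniz rule applied to (7.3) gives
$$d\lambda(I^*)\equiv C_1Z_\ell(1)\,\epsilon_\ell\,L(E^\mu,1)\,dL^{(\ell)}(E,\cdot\,,1).$$
Substitute both into (7.5), and cancel $C_1Z_\ell(1)\epsilon_\ell L(E^\mu,1)$, which has bounded valuation. ∎

## 8. The Birch and Swinnerton-Dyer formula

*Proof of Theorem 1.1.* Take $\mathbf x$ and $H$ from Theorem 7.1. As $h_\infty(\mathbf x)\ne0$, the group $E(F)$ is infinite and $\mathbf x$ has nonzero symmetric part. Choose a tame sequence by Lemma 6.2. By (7.1) and Theorem 7.1,
$$d\Theta_{S\cup\ell}(\xi_E\,\cdot)\equiv\mathrm{unit}\cdot e_S\,\#E(k_\ell)\,L'(E,1)\,\frac{h_\eta(\mathbf x)}{h_\infty(\mathbf x)},\tag{8.1}$$
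and this has bounded valuation.

**Step 1: the rank.** Specialize Theorem 1.2 at $\xi_E(1+\varepsilon\eta)$, modulo $p^N$ and $\varepsilon^2$. The Selmer complex is represented by a matrix $\mathsf M_0+\varepsilon\mathsf M_1$. Here $\mathsf M_0$ represents $C=C_{S\cup\ell}(\xi_E)$ over $\mathbb Z_p$, and $\mathsf M_1$ induces cup product with $\eta$. So (8.1) is $\equiv\mathrm{unit}\cdot\mathrm{tr}(\mathrm{adj}(\mathsf M_0)\mathsf M_1)$, and $\mathsf M_0$ has corank at most one.

We compare $C$ with the Bloch–Kato complex $R\Gamma_f(L,T)$. At $w\in S$ or $w\mid\ell$, the Kummer condition is the finite group $E(L_w)[\mathfrak p^\infty]$. At $w\mid\mathfrak p$, it is all of $H^1(L_w,T)$, and $H^2(L_w,T)$ is dual to $E(L_w)[\bar{\mathfrak p}^\infty]$. Thus $C$ differs from $R\Gamma_f(L,T)$ by finite groups in degree two, of total order $\doteq t_S\,\#E(k_\ell)$.

By Shapiro's lemma, the cohomology of $R\Gamma_f(L,T)$ is that attached to $T_pE$ over $F$. In degree two it is dual to $\mathrm{Sel}_{p^\infty}(E/F)$. So this Selmer group has corank at most one. Hence $E(F)$ has rank one and $\mathrm{Sha}(E/F)[p^\infty]$ is finite.

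**Step 2: the valuation.** Let $P$ generate $E(F)$ modulo torsion. Then $\mathbf x$ is a multiple of $P\otimes P$. So the last factor of (8.1) is $h_\eta(P,P)/\mathrm{Reg}(E/F)$.

Let $x$ generate $\ker\mathsf M_0$, and let $y$ generate $\mathrm{Hom}(\operatorname{coker}\mathsf M_0,\mathbb Z_p)$. By the Smith normal form and duality,
$$\mathrm{tr}(\mathrm{adj}(\mathsf M_0)\mathsf M_1)\equiv\mathrm{unit}\cdot\#H^2(C)_{\rm tor}\cdot\mathrm{Tr}(\eta\cup x\cup y).$$

The group $H^1_f(L,T)$ is $E(F)\otimes\mathbb Z_p$. The group $H^2_f(L,T)$ is an extension of $\mathrm{Hom}(E(F),\mathbb Z_p)$ by a group of order $\#\mathrm{Sha}(E/F)[p^\infty]$. The group $H^3_f(L,T)$ is dual to $E(F)[p^\infty]$ (see [BF, §2]). By the projection formula, the triple product over $L$ is $h_\eta$ over $F$. Multiplicativity of determinants in the comparison of Step 1 shows that (8.1) is
$$\equiv\mathrm{unit}\cdot t_S\,\#E(k_\ell)\,\frac{\#\mathrm{Sha}(E/F)[p^\infty]}{(\#E(F)_{\rm tor})^2}\,h_\eta(P,P).$$

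Both $\#E(k_\ell)$ and $h_\eta(P,P)$ have bounded valuation. For large $N$ we can cancel them, and we find
$$e_S\,\frac{L'(E,1)}{\mathrm{Reg}(E/F)}\doteq t_S\,\frac{\#\mathrm{Sha}(E/F)[p^\infty]}{(\#E(F)_{\rm tor})^2}.$$
By Lemma 2.1, this is the asserted equality of valuations for $\iota(\mathcal Q)$, where $\mathcal Q=L'(E,1)/(\Omega_E\mathrm{Reg}(E/F))$.

**Step 3: rationality.** Blasius [Bl] proved Deligne's conjecture for Hecke characters of CM fields. For the characters $\psi\cdot\nu\circ N_{L/F}$, it says that $\tau(\nu)L^{(\ell)}(E,\nu,1)/\Omega_E$ is algebraic and $\mathrm{Gal}(\bar{\mathbb Q}/K)$-equivariant in $\nu$. Here $\tau(\nu)$ is the appropriately normalized Gauss sum at $\ell$, a bounded function with $\tau(1)=-1$.

This product therefore has coefficients $a_j$ in $K$. Its derivative is $\equiv-dL^{(\ell)}(E,\cdot\,,1)/\Omega_E$. Letting $N\to\infty$ in Theorem 7.1 shows that $\iota(\mathcal Q)\in\mathbb Q_p$.

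This holds for every split $p$ and every $\iota$. So $\mathcal Q$ is algebraic, and each prime of $K$ above a split $p$ splits completely in $K(\mathcal Q)$. By Chebotarev's theorem $\mathcal Q\in K$. Since $\mathcal Q$ is real, it is rational. ∎

## References

[Bl] D. Blasius, *On the critical values of Hecke L-series*, Ann. of Math. 124 (1986).

[BF] A. Burungale and M. Flach, *The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication*, arXiv:2206.09874.

[Ca] F. Castella, *Tamagawa number conjecture for CM modular forms and Rankin–Selberg convolutions*, arXiv:2407.11891.

[Co] P. Colmez, *Résidu en s = 1 des fonctions zêta p-adiques*, Invent. Math. 91 (1988).

[DS] S. Dasgupta and M. Spieß, *Partial zeta values, Gross's tower of fields conjecture, and Gross–Stark units*, J. Eur. Math. Soc. 20 (2018).

[Di1] D. Disegni, *p-adic heights of Heegner points on Shimura curves*, arXiv:1304.5204.

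[Di2] D. Disegni, *The p-adic Gross–Zagier formula on Shimura curves*, arXiv:1510.02114.

[FH] S. Friedberg and J. Hoffstein, *Nonvanishing theorems for automorphic L-functions on GL(2)*, Ann. of Math. 142 (1995).

[Gi] R. Gillard, *Fonctions L p-adiques des corps quadratiques imaginaires et de leurs extensions abéliennes*, J. reine angew. Math. 358 (1985).

[Gr] B. Gross, *On the values of abelian L-functions at s = 0*, J. Fac. Sci. Univ. Tokyo 35 (1988).

[Hs] M.-L. Hsieh, *Eisenstein congruence on unitary groups and Iwasawa main conjectures for CM fields*, J. Amer. Math. Soc. 27 (2014).

[JLK] J. Johnson-Leung and G. Kings, *On the equivariant main conjecture for imaginary quadratic fields*, J. reine angew. Math. 653 (2011).

[KS] G. Kings and J. Sprang, *Eisenstein–Kronecker classes, integrality of critical values of Hecke L-functions and p-adic interpolation*, arXiv:1912.03657.

[LLT] Y. Li, Y. Liu and Y. Tian, *On the Birch and Swinnerton-Dyer conjecture for CM elliptic curves over Q*, arXiv:1605.01481.

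[MR] B. Mazur and K. Rubin, *Kolyvagin systems*, Mem. Amer. Math. Soc. 168 (2004).

[MT] B. Mazur and J. Tate, *Refined conjectures of the "Birch and Swinnerton-Dyer type"*, Duke Math. J. 54 (1987).

[Mi] J. S. Milne, *Arithmetic Duality Theorems*, 2nd ed., 2006.

[Ne] J. Nekovář, *On p-adic height pairings*, Séminaire de Théorie des Nombres, Paris 1990–91, Birkhäuser, 1993.

[OA] OpenAI, *Exact Birch–Swinnerton-Dyer formula from low Selmer corank*, preprint, October 2026.

[OV] H. Oukhaba and S. Viguié, *On the μ-invariant of Katz p-adic L functions attached to imaginary quadratic fields*, Forum Math. 28 (2016).

[PR] B. Perrin-Riou, *Points de Heegner et dérivées de fonctions L p-adiques*, Invent. Math. 89 (1987).

[Ri] K. Ribet, *Kummer theory on extensions of abelian varieties by tori*, Duke Math. J. 46 (1979).

[Ru] K. Rubin, *The "main conjectures" of Iwasawa theory for imaginary quadratic fields*, Invent. Math. 103 (1991).

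[Sw] N. Sweeting, *Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory*, preprint, 2020.

[WXX] X. Wan, Z. Xiang and R. Xu, *The Birch and Swinnerton-Dyer formula for CM elliptic curves of analytic rank one*, arXiv preprint, November 2026.

[YZZ] X. Yuan, S.-W. Zhang and W. Zhang, *The Gross–Zagier Formula on Shimura Curves*, Ann. of Math. Studies 184, Princeton, 2013.
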